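\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Prev}{P^{\mathsf{rev}}}

\title{Almost $k$-wise Independent Permutations from\\ $O(nk+n\log(n/\eps))$ Random Reversible Gates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\allowdisplaybreaks
\maketitle

\begin{abstract}
We show that $O(nk+n\log(n/\eps))$ random $3$-bit gates on $n$ wires give an $\eps$-approximately $k$-wise independent permutation, for $k\le 2^{(1-\beta)n}$ and any fixed $\beta>0$. The bound holds even if the wiring of the circuit is public, and it is then optimal up to a constant factor. We also determine the order of the spectral gap, the log-Sobolev constant and the pointwise mixing time for all $2\le k\le 2^n-2$. Both results come from a structure theorem for functions that are nearly invariant under a random gate.
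\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

How many random gates does a reversible circuit need before it acts on any $k$ inputs like a uniformly random permutation? The question goes back to Gowers~\cite{Gow96}, and it serves as a statistical model for the security of block ciphers.

\begin{definition}[Approximate $k$-wise independence]
A random permutation $\bm g$ of $\bits^n$ is \emph{$\eps$-approximately $k$-wise independent} if it sends each $k$-tuple of distinct strings to within total variation distance $\eps$ of a uniformly random such tuple.
\end{definition}

The standard model composes independent \emph{width-$2$ gates} (Definition~\ref{def:gate}). Each has a random \emph{wiring}, which selects a target wire and two control wires, and a random \emph{truth table}, which says for which values of the controls the target is flipped. Gowers showed that $\mathrm{poly}(n,k,\log(1/\eps))$ random gates suffice. The polynomial was lowered by Hoory, Magen, Myers and Rackoff~\cite{HMMR05}, by Brodsky and Hoory~\cite{BH08}, and by He and O'Donnell~\cite{HO24}.

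The best bounds we know of come from two papers, and neither bound implies the other. Gretta, He and Pelecanos~\cite{GHP25} used log-Sobolev inequalities to show that
\[
nk\cdot\mathrm{polylog}(n,k)\cdot\log(1/\eps)
\]
gates suffice for $k\le 2^{n/50}$. Chen, Haah, Haferkamp, Liu, Metger and Tan~\cite{CHH25} used Kassabov's expanders~\cite{Kas07} to prove a spectral gap of $\Omega(n^{-3})$ for all $k$, and of $\Omega(1/(n\log^3(nk)))$ for $k\le O(2^{n/6.1})$. In the latter range this gives
\[
O\big(n(nk+\log(1/\eps))\log^3(nk)\big)
\]
gates. The first bound multiplies $k$ by $\log(1/\eps)$, and the second is quadratic in $n$. For exponentially large $k$, both lose further powers of $n$ through their logarithmic factors.

There has been recent progress on the quantum version of the question. Baer and Haah~\cite{BH26} proved gaps of optimal order for random unitary and Clifford circuits, in all representations. Liu and Helsen~\cite{LH26} built structured unitary designs of nearly optimal depth. A spectral gap alone cannot give what we are after, however. The gap of a random reversible circuit is at most $1/n$, and the usual conversion to a mixing time costs a factor $nk$.

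Our main theorem removes the hidden logarithmic factors from the bound of~\cite{GHP25}, makes the dependence on $\eps$ additive, and widens the range of $k$. We say that the guarantee holds \emph{with public wiring} if the output is close to uniform even conditionally on the wiring of all the gates, on average over that wiring (Definition~\ref{def:public}). This is a stronger requirement, in which only the truth tables are secret.

\begin{theorem}\label{thm:main}
Fix $\beta\in(0,1)$. Let $n\ge4$, $1\le k\le\min\{2^{(1-\beta)n},2^n-2\}$ and $0<\eps\le1/4$. A circuit of
\[
O_\beta\big(nk+n\log(n/\eps)\big)
\]
random width-$2$ gates is $\eps$-approximately $k$-wise independent, even with public wiring.
\end{theorem}

With public wiring this is optimal up to the constant (Lemma~\ref{lem:lower}). With secret wiring the lower bound is $\Omega(nk/\log n+n\log(n/\eps))$. So in that setting Theorem~\ref{thm:main} is optimal when $k=O(\log(n/\eps))$ and is always within a factor $O(\log n)$ of optimal. We do not close this last gap.

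Our second theorem has no restriction on $k$ beyond the necessary one.

\begin{theorem}\label{thm:gap}
Let $n\ge4$, $2\le k\le2^n-2$ and $0<\eps\le1/4$. The Markov chain that applies a random width-$2$ gate to $k$ distinct strings has spectral gap $\Theta(1/n)$ and log-Sobolev constant $\Theta(1/(n^2k))$. The number of steps it needs for all transition probabilities to be within a factor $1\pm\eps$ of uniform is $\Theta(n(nk+\log(1/\eps)))$.
\end{theorem}

This sharpens the gaps of~\cite{CHH25} and the log-Sobolev bound $\Omega(1/(n^3k))$ of~\cite{GHP25}. (The gates in~\cite{CHH25} are uniformly random permutations of three bits. These form a larger group on each triple of wires, so our lower bound on the gap holds for them too.) When $k=2^{n-o(n)}$, Theorem~\ref{thm:gap} is also our best bound in total variation.

\subsection{Proof overview}

We view a $k$-tuple of strings as a $k\times n$ matrix, with one row for each string and one column for each wire. Some functions of this matrix relax slowly. For example, a function of $s$ columns is untouched by all but an $s/n$ fraction of the gates. Our structure theorem (Theorem~\ref{thm:structure}) is a converse. If the normalized Dirichlet form of a function is at most a small multiple of $s/n$, then the function correlates with one that is invariant under all even permutations acting on some $n-s$ wires. Taking $s$ below $1$ gives the spectral gap, and taking $s$ linear in $n$ gives Theorem~\ref{thm:main}.

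The structure theorem is proved by adding one wire at a time. This kind of induction is familiar from the Kac walk~\cite{CCL03,Cap08} and from random circuits~\cite{HH21,HO24}. We apply it to a single vector, which need not be an eigenvector. Each step uses an \emph{overlap lemma}, saying that random permutations of two overlapping sets of wires nearly compose to a random permutation of their union. Such lemmas appear in~\cite{BHH16} for unitaries and in~\cite{HO24,CHH25} for permutations, where the overlap has to grow with $k$. Ours holds in every representation. It uses only the fact that alternating groups have no small representations, in the spirit of~\cite{Gow08,GV19}.

For mixing, we show that the chain soon reaches a \emph{flat} state, one whose probability is at most $2^n$ times what it would be after randomizing all but a few wires. The non-flat states form a set that expands at a constant rate, so the chain leaves it within $O(nk)$ steps. This use of small-set expansion is akin to the spectral profile method~\cite{GMT06}. Provided the state is also \emph{generic}, a notion adapted from~\cite{BH08}, flatness confines almost all of the missing entropy to a few columns. A typical circuit makes any few output columns nearly independent of any few input columns. So at a second flat time only $O(k+n+\log(1/\eps))$ bits of entropy are missing.

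If $k+\log(1/\eps)$ is at least of order $n$, the spectral gap removes these bits quickly enough. Otherwise we must gain $\Omega(n)$ bits from only $O(n\log n)$ gates. Here we borrow the idea of linear trails from cryptanalysis~\cite{DR02}. In a typical circuit every Fourier trail must at some point involve $\Omega(n)$ wires, and while it does, the structure theorem gives contraction at a constant rate per gate.

\section{Preliminaries}

\paragraph{Notation.}
Let $N=2^n$. Logarithms are natural, and $\binom{n}{\le s}=\sum_{j\le s}\binom nj$. Let $V=(\bits^n)^k$ be the set of $k\times n$ binary matrices, and let $\Theta_{k,N}\subseteq V$ consist of those with distinct rows. Their uniform distributions are $u$ and $\pi$. Densities and norms of functions on $V$ are taken with respect to $u$, and $\|\cdot\|$ is the $2$-norm or the operator norm. For $S\subseteq[n]$, we write $x_S$ for the columns of $x$ in $S$, and $E_S$ for conditional expectation given $x_S$. We often use
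\begin{equation}\label{eq:falling}
M(M-1)\cdots(M-j+1)\ge (M/e)^j\qquad(1\le j\le M).
\end{equation}

\begin{definition}[Width-$2$ gates]\label{def:gate}
A \emph{wiring} is a triple $w=(i,j,j')$ of distinct elements of $[n]$, and a \emph{truth table} is a function $h:\bits^2\to\bits$. The corresponding gate replaces bit $i$ of $y\in\bits^n$ by $y_i\oplus h(y_j,y_{j'})$. In a random gate, $w$ and $h$ are uniform and independent.\footnote{One may also allow $j=j'$, as the definition in~\cite{GHP25} does. The Dirichlet form is then at least $\frac{n-2}{n-1}$ times ours, and the other estimates below are unchanged.}
\end{definition}

\subsection{Averaging over subgroups}

For $U\subseteq[n]$ with $|U|\ge4$, let $G_U$ be the group $\Alt(\bits^U)$, acting on the wires in $U$ and fixing the other wires. Let $G=G_{[n]}$. It acts on $V$ row by row. We use three standard facts.
\begin{itemize}
\item The width-$2$ gates with wiring inside $U$ generate $G_U$~\cite{CG75,SPMH03}.
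\item The group $\Alt(M)$ is $(M-2)$-transitive.
\item For $M\ge6$, every nontrivial irreducible representation of $\Alt(M)$ has dimension at least $M-1$.
\end{itemize}

Given a finite-dimensional unitary representation of $G$ and a subgroup $H$, let $P_H$ be the average of the elements of $H$. It is the orthogonal projection onto the $H$-invariant vectors. We abbreviate $P_{G_U}$ to $P_U$. The sixteen gates with wiring $w$ form a subgroup, whose projection we call $P_w$. If $A,B\le H$, then decomposing under $H$ shows that
\begin{equation}\label{eq:irreps}
\|P_AP_B-P_H\|\le\max_\rho\|\rho(P_A)\rho(P_B)\|,
\end{equation}
where $\rho$ ranges over the nontrivial irreducible representations of $H$.

\subsection{Spectral gap and log-Sobolev constant}

A reversible chain $P$ with stationary distribution $\pi$ has Dirichlet form $\cE(f)=\langle f,(I-P)f\rangle_\pi$. Its spectral gap is $\gamma=\inf\cE(f)/\mathrm{Var}_\pi f$ and its log-Sobolev constant is $\alpha=\inf\cE(f)/\mathrm{Ent}_\pi f^2$, where $\mathrm{Ent}_\pi f=\E_\pi[f\log(f/\E_\pi f)]$.

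\begin{lemma}[\cite{DSC96}, Corollary A.4]\label{lem:dsc}
If the smallest stationary probability is $\pi_*<1/2$, then $\alpha\ge\gamma(1-2\pi_*)/\log(1/\pi_*-1)$.
\end{lemma}

\section{The Markov chain}

Throughout, $n\ge4$ and $1\le k\le N-2$.

\begin{definition}[The circuit chain and its distance to uniform]\label{def:public}
Start from $\bm X_0=x\in\Theta_{k,N}$, and obtain $\bm X_t$ by applying a fresh random gate, with wiring $\bm w_t$, to every row of $\bm X_{t-1}$. The transition matrix is $\Prev=\E_{\bm w}P_{\bm w}$. Let $f_t$ be the density of $\bm X_t$ conditional on all the wirings, so that
\[
f_0=N^k\one_{\{x\}},\qquad f_t=P_{\bm w_t}f_{t-1}.
\]
The \emph{distance to uniform with public wiring} is $\Delta(t)=\max_x\E\,\|f_tu-\pi\|_{\mathrm{TV}}$.
\end{definition}

The function $\Delta$ is nonincreasing, and by convexity it bounds the ordinary total variation distance. The Dirichlet form of the chain makes sense in any unitary representation of $G$:
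\begin{equation}\label{eq:dirichlet}
\cE(v)=\E_{\bm w}\|v-P_{\bm w}v\|^2=\|v\|^2-\E_{\bm w}\|P_{\bm w}v\|^2 .
\end{equation}
We state our main tool now and prove it in Sections~\ref{sec:overlap} and~\ref{sec:structure}.

\begin{theorem}[Structure theorem]\label{thm:structure}
There is an absolute constant $C_0\ge1$ such that the following hold for every vector $v$ in every unitary representation of $G$.
\begin{enumerate}
\item[(i)] $\|v-P_{[n]}v\|^2\le C_0n\,\cE(v)$.
\item[(ii)] If $1\le s\le n-25$ and $\cE(v)\le\frac{s}{C_0n}\|v\|^2$, then $\sum_{|S|=s}\|P_{S^c}v\|^2\ge\|v\|^2$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:gap}
For every $v$, every $t$, and all $x,y\in\Theta_{k,N}$,
\begin{gather}
\E\|P_{\bm w_t}\cdots P_{\bm w_1}v-P_{[n]}v\|^2\le e^{-t/(C_0n)}\|v\|^2,\label{eq:l2}\\
|(\Prev)^t(x,y)-\pi(y)|\le e^{-t/(C_0n)},\qquad \Delta(t)\le N^{k/2}e^{-t/(2C_0n)}.\label{eq:pointwise}
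\end{gather}
\end{corollary}

\begin{proof}
Apply (i) and~\eqref{eq:dirichlet} repeatedly to $v-P_{[n]}v$ to get~\eqref{eq:l2}. Since $G$ is transitive on $\Theta_{k,N}$, part (i) also gives $\Prev$ a spectral gap of at least $1/(C_0n)$. As $\Prev$ is symmetric and positive semidefinite, the first bound in~\eqref{eq:pointwise} follows. The second is~\eqref{eq:l2} with $v=f_0$.
\end{proof}

Before going on, we record the lower bounds and deduce Theorem~\ref{thm:gap}.

\begin{lemma}\label{lem:lower}
Let $\eps\le1/4$. If $t$ random gates are $\eps$-approximately $k$-wise independent, then $t=\Omega(nk/\log n+n\log(n/\eps))$. If $\Delta(t)\le\eps$, then $t=\Omega(nk+n\log(n/\eps))$.
\end{lemma}

\begin{proof}
The chain can reach at most $(16n^3)^t$ states in $t$ steps, and at most $16^t$ once the wiring is fixed. It must reach $\frac34|\Theta_{k,N}|\ge\frac34(N/e)^k$ of them, which gives the first term in each bound. A single row performs the lazy random walk on the hypercube. That walk has $\frac14$-mixing time $\Omega(n\log n)$ and relaxation time $n$, so its $\eps$-mixing time is also at least $(n-1)\log(1/(2\eps))$; see~\cite[Chapters 7 and 12]{LP17}.
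\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
We have $\gamma\ge1/(C_0n)$, and the function $(-1)^{x_{1,1}}$ has eigenvalue $1-1/n$. Lemma~\ref{lem:dsc} gives $\alpha=\Omega(1/(n^2k))$, and~\eqref{eq:pointwise} gives the upper bound on pointwise mixing.

For the matching bounds, let $m=\lfloor k/2\rfloor$. Let $A\subseteq\Theta_{k,N}$ be the set of states in which, for each $a\le m$, rows $2a-1$ and $2a$ differ exactly in column $1$. Revealing the rows in order and using~\eqref{eq:falling},
\[
\pi(A)=\prod_{a=1}^m\frac1{N-2a+1}\le\prod_{j=1}^{2m}(N-j)^{-1/2}\le\Big(\frac e{N-1}\Big)^m\le2^{-nk/6}.
\]
A gate preserves $A$ unless wire $1$ is one of its controls, which has probability at most $2/n$. The test function $\one_A$ therefore gives $\alpha\le2/(n\log(1/\pi(A)))=O(1/(n^2k))$. Also, the chain started in $A$ is in $A$ at time $t$ with probability at least $(1-2/n)^t$. Pointwise mixing requires this to be at most $\frac54\,2^{-nk/6}$, so $t=\Omega(n^2k)$. The term $n\log(1/\eps)$ comes from Lemma~\ref{lem:lower}.
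\end{proof}

\section{The Overlap of Two Alternating Groups}\label{sec:overlap}

We write $U+a$ for $U\cup\{a\}$.

\begin{lemma}\label{lem:overlap}
Let $|U|=m\ge4$, and let $a,b$ be distinct wires outside $U$. In every unitary representation,
\[
\|P_{U+a}P_{U+b}-P_{U+a+b}\|\le\theta_m:=4\cdot2^{-m/4}.
\]
\end{lemma}

\begin{proof}
Let $M=2^m$. The values $\mu,\nu$ of wires $a,b$ cut $\bits^{U+a+b}$ into four quarters of size $M$. We use the following subgroups of $G_{U+a+b}$.
\begin{itemize}
\item $Q\cong\Alt(M)^4$ applies its own even permutation $g_{\mu\nu}$ to each quarter.
\item $Q_a\le Q$ consists of the elements for which $g_{\mu\nu}$ depends only on $\mu$, and $Q_b\le Q$ of those for which it depends only on $\nu$. Thus $Q_a\le G_{U+a}$ and $Q_b\le G_{U+b}$.
\item $H_a\cong\Alt(2M)^2$ applies its own even permutation of $\bits^{U+a}$ for each value of $\nu$. It contains both $Q$ and $G_{U+a}$. The group $H_b$ is defined symmetrically.
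\end{itemize}
Using Claims~\ref{cl:one}, \ref{cl:two} and~\ref{cl:three} below, in this order,
\[
P_{U+a}P_{U+b}=P_{U+a}P_{Q_a}P_{Q_b}P_{U+b}\approx(P_{U+a}P_Q)(P_QP_{U+b})\approx P_{H_a}P_{H_b}\approx P_{U+a+b}.
\]
All factors are contractions, so the total error is at most $\frac1{M-1}+2\cdot1.1M^{-1/4}+M^{-1/4}\le4M^{-1/4}$.
\end{proof}

We now prove the three claims. Each uses~\eqref{eq:irreps}. The first is a form of the mixing of interleaved products studied by Gowers and Viola~\cite{GV19}.

\begin{claim}\label{cl:one}
$\|P_{Q_a}P_{Q_b}-P_Q\|\le1/(M-1)$.
\end{claim}

\begin{proof}
Take a nontrivial irreducible representation $\rho_{00}\otimes\rho_{01}\otimes\rho_{10}\otimes\rho_{11}$ of $Q$. By Schur's lemma, one of the two projections vanishes unless this has the form $\rho\otimes\rho^*\otimes\rho^*\otimes\rho$. In that case $\rho$ is nontrivial and both projections have rank one. In an orthonormal basis $(e_p)$ of $\rho$, their ranges are spanned by the unit vectors
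\[
\frac1{\dim\rho}\sum_{p,q}e_p\otimes e_p^*\otimes e_q^*\otimes e_q
\qquad\text{and}\qquad
\frac1{\dim\rho}\sum_{p,q}e_p\otimes e_q^*\otimes e_p^*\otimes e_q .
\]
Their inner product is $1/\dim\rho\le1/(M-1)$.
\end{proof}

\begin{claim}\label{cl:two}
$\|P_{U+a}P_Q-P_{H_a}\|\le1.1M^{-1/4}$, and likewise for $b$.
\end{claim}

\begin{proof}
Write $H_a=\Gamma\times\Gamma$ with $\Gamma=\Alt(2M)$. Then $G_{U+a}$ is the diagonal subgroup, and $Q=J\times J$ with $J=\Alt(M)^2\le\Gamma$. A nontrivial irreducible representation of $H_a$ has a diagonally invariant vector only if it is $\rho\otimes\rho^*\cong\mathrm{End}(\rho)$ with $\rho$ nontrivial. The invariant vectors are then spanned by the unit vector $I/\sqrt{\dim\rho}$. The projection $P_Q$ sends this vector to $\rho(P_J)/\sqrt{\dim\rho}$, whose squared norm is $\dim\rho^J/\dim\rho$. Here $\rho^J$ is the space of $J$-invariants.

By Frobenius reciprocity, $\sum_\rho(\dim\rho^J)^2$ is the number of double cosets of $J$ in $\Gamma$. The stabilizer in $\Gamma$ of an $M$-element set has $M+1$ double cosets, one for each intersection size, and $J$ has index $2$ in it. So the sum is at most $4(M+1)$. Since $M\ge16$,
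\[
\frac{\dim\rho^J}{\dim\rho}\le\frac{2\sqrt{M+1}}{2M-1}\le1.21M^{-1/2}.\qedhere
\]
\end{proof}

\begin{claim}\label{cl:three}
$\|P_{H_a}P_{H_b}-P_{U+a+b}\|\le M^{-1/4}$.
\end{claim}

\begin{proof}
The operator $P_{H_a}P_{H_b}$ is the average over the product set $H_aH_b$. An element of $H_a\cap H_b$ preserves each quarter and has the same sign on all four, so $|H_a\cap H_b|=(M!)^4/8$. By Plancherel's formula, each irreducible representation $\rho$ of $\Alt(4M)$ satisfies
\[
\dim\rho\cdot\|\rho(P_{H_a})\rho(P_{H_b})\|^2\le\frac{|\Alt(4M)|\,|H_a\cap H_b|}{|H_a|\,|H_b|}=\binom{4M}{2M}\Big/\binom{2M}{M}^2\le2\sqrt M .
\]
The last step uses $4^j/(2\sqrt j)\le\binom{2j}j\le4^j/\sqrt{\pi j}$. For nontrivial $\rho$ we have $\dim\rho\ge4M-1\ge2M$.
\end{proof}

\section{The Dirichlet Form of the Circuit Chain}\label{sec:structure}

This section derives Theorem~\ref{thm:structure} from Lemma~\ref{lem:overlap}. Fix a unit vector $v$. For $4\le m\le n$, let
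\[
\lambda_m=\E_{|\bm U|=m}\|P_{\bm U}v\|^2,
\]
a nonincreasing sequence in $[0,1]$. When $\lambda_m>0$ and $m<n$, let $e_m=1-\lambda_{m+1}/\lambda_m$. The key point is that $(n-m)e_m$ can barely increase with $m$.

\begin{lemma}\label{lem:step}
If $4\le m\le n-2$ and $\lambda_{m+1}>0$, then $(1-\theta_m)(n-m-1)e_{m+1}\le(n-m)e_m$.
\end{lemma}

\begin{proof}
For distinct $a,b\notin U$, put $y_a=(P_{U+a}-P_{U+a+b})v$ and $y_b=(P_{U+b}-P_{U+a+b})v$. Then
\[
\langle P_{U+a}v,P_{U+b}v\rangle=\|P_{U+a+b}v\|^2+\langle y_a,(P_{U+a}P_{U+b}-P_{U+a+b})y_b\rangle .
\]
By Lemma~\ref{lem:overlap}, the last term has modulus at most $\theta_m(\|y_a\|^2+\|y_b\|^2)/2$. Over a random choice of $U,a,b$, each of $\|y_a\|^2$ and $\|y_b\|^2$ has mean $\lambda_{m+1}-\lambda_{m+2}$.

Let $q=n-m$, and let $z_U$ be the average of $P_{U+a}v$ over the $q$ wires $a\notin U$. Separating the terms with $a=b$ from the rest,
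\begin{align*}
\E\|z_{\bm U}\|^2&\le\frac1q\lambda_{m+1}+\frac{q-1}q\big(\lambda_{m+2}+\theta_m(\lambda_{m+1}-\lambda_{m+2})\big)\\
&=\lambda_{m+1}\Big(1-\frac{q-1}q(1-\theta_m)e_{m+1}\Big).
\end{align*}
On the other hand $\lambda_{m+1}=\E\langle P_{\bm U}v,z_{\bm U}\rangle$, so Cauchy--Schwarz gives $\E\|z_{\bm U}\|^2\ge\lambda_{m+1}^2/\lambda_m=\lambda_{m+1}(1-e_m)$. Comparing the two bounds proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
The gates inside $U$ generate $G_U$, which has finitely many irreducible representations. So there is an absolute constant $B\ge1$ such that
\[
\|v-P_Uv\|^2\le B\,\E_{\bm w\subseteq U}\|v-P_{\bm w}v\|^2\qquad\text{whenever }4\le|U|\le25.
\]
Take $C_0=2B$. This proves (i) for $n\le25$, so assume $n>25$ and $\|v\|=1$. Put $D=C_0n\,\cE(v)$. Averaging over $U$ gives $1-\lambda_{25}\le B\cE(v)=D/(2n)$. We claim that
\begin{equation}\label{eq:product}
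\lambda_m\ge\prod_{j=0}^{m-1}\Big(1-\frac D{n-j}\Big)>0\qquad\text{if }25\le m\le n\text{ and }D<n-m+1 .
\end{equation}
The case $m=25$ is immediate. Also $e_{24}\le1-\lambda_{25}$, so $(n-24)e_{24}\le D/2$. Since $\sum_{j\ge24}\theta_j<1/2$, the product of the numbers $1-\theta_j$ over $j\ge24$ is at least $1/2$. Hence Lemma~\ref{lem:step} gives $(n-j)e_j\le D$ for every $24\le j<n$ with $\lambda_j>0$. That is, $\lambda_{j+1}\ge(1-\frac D{n-j})\lambda_j$, and~\eqref{eq:product} follows by induction.

For (i), we may assume $P_{[n]}v=0$, because subtracting $P_{[n]}v$ changes neither side. Then $\lambda_n=0$, so~\eqref{eq:product} with $m=n$ forces $D\ge1$. For (ii) we have $D\le s$, and~\eqref{eq:product} gives
\[
\lambda_{n-s}\ge\prod_{j=0}^{n-s-1}\frac{n-j-s}{n-j}=\binom ns^{-1}.\qedhere
\]
\end{proof}

\section{Contraction over Short Circuits via Linear Trails}\label{sec:trails}

The spectral gap needs about $n^2$ gates to shrink a function by a factor $e^{-\Omega(n)}$. Here we get the same contraction from $O(n\log n)$ gates, after discarding rare circuits and rare states. In this section $n$ is sufficiently large, $k\le n$, and all constants are absolute. The rare states are
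\[
\cB=\{x\in V:\text{ two rows of $x$ are at Hamming distance at most }n/20\}.
\]

\begin{lemma}\label{lem:distance}
For every starting state in $\Theta_{k,N}$, we have $\Pr[\bm X_t\in\cB]\le k^2\big(ne^{-t/(10n)}+16n2^{-n/20}\big)$.
\end{lemma}

\begin{proof}
Follow the distance $m\ge1$ between two rows. If they agree on both controls, a gate does not change their difference. Otherwise it resamples the target bit of the difference. So while $m\le n/10$, the distance goes up by one with probability at least $0.45m/n$, and down by one with probability at most $\frac{m(m-1)}{n(n-1)}$. In this range, one step multiplies $1/m$ by at most $1-\frac1{10n}$ in expectation, and $2^{-m}$ by at most $1-\frac1{8n}$.

The first estimate shows that the distance stays at most $n/10$ until time $t$ with probability at most $ne^{-t/(10n)}$. The second shows that at all times $\E2^{-\bm m_{t+1}}\le(1-\frac1{8n})\E2^{-\bm m_t}+2\cdot2^{-n/10}$. Starting from the first time the distance exceeds $n/10$, we therefore have $\E2^{-\bm m_t}\le16n2^{-n/10}$ forever. Markov's inequality and a union bound over pairs finish the proof.
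\end{proof}

To discard rare circuits without losing all the randomness, we reveal some of the truth tables. Declare each gate \emph{exposed} independently with probability $1/2$. The \emph{record} of a circuit lists all wirings, the set of exposed gates, and their truth tables. Given the record, gate $t$ acts on densities by a contraction $A_t$. This is a permutation operator if the gate is exposed, and $P_{\bm w_t}$ if it is not. By~\eqref{eq:dirichlet},
\begin{equation}\label{eq:half}
\E\|A_tv\|^2=\|v\|^2-\tfrac12\cE(v).
\end{equation}

\begin{lemma}\label{lem:window}
There are constants $C_1,c_1>0$ with the following property. Let $C_1n\log n\le T\le n^3$ and $W=A_T\cdots A_1$. There is an event $\cG$, determined by the record, with $\Pr[\cG]\ge1-e^{-c_1T/n}$, such that
\[
\E\big[\one_\cG\|Wv\|\big]\le e^{-c_1n}
\]
for every $v:V\to\mathbb R$ with mean zero, $\|v\|\le1$ and $\|\one_\cB v\|\le2^{-n/3}$.
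\end{lemma}

The proof is Fourier-analytic. Let $\eta=2^{-28}$ and $d=\lfloor\eta n\rfloor$. For a mask $\xi\in\bits^n$, let $\chi_\xi(y)=(-1)^{\xi\cdot y}$, and let $|\xi|$ be its Hamming weight. Call a gate \emph{marked} if it is exposed and $h(y_j,y_{j'})=y_j$. This has probability $1/32$, independently of the wiring.

\begin{definition}[Trails]
The \emph{successors} of a mask $\xi$ under a gate with wiring $(i,j,j')$ are:
\begin{itemize}
\item $\xi$ alone, if $\xi_i=0$;
\item $\xi$ with bit $j$ flipped, if $\xi_i=1$ and the gate is marked;
\item all masks that agree with $\xi$ outside $\{j,j'\}$, otherwise.
\end{itemize}
A \emph{light trail} is a sequence of masks, each a successor of the previous one under the next gate, all of whose weights lie in $[1,d]$.
\end{definition}

The successor relation is symmetric, depends only on the record, and takes nonzero masks to nonzero masks. Composing $\chi_\xi$ with a gate multiplies it by $(-1)^{\xi_ih(y_j,y_{j'})}$, so the result is a combination of characters of successors of $\xi$. A character of $V$ is indexed by a $k\times n$ matrix of masks, and its \emph{weight} is the number of nonzero columns. Thus $A_t$ sends a character to a combination of characters in which each row has been replaced by a successor. In particular, it changes weights by at most $2$.

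\begin{proof}[Proof of Lemma~\ref{lem:window}]
Let $T'=\lfloor T/2\rfloor$, and let $\cG$ be the event that no light trail runs through the first $T'$ gates. Claim~\ref{cl:trail} below bounds its probability. Let $\Pi$ be the projection onto characters with weight in $[1,d]$. Define
\[
v_0=\Pi v,\quad y_0=v-v_0,\qquad v_t=\Pi A_tv_{t-1},\quad y_t=A_tv_{t-1}-v_t\quad(1\le t\le T').
\]
Suppose $v_{T'}\ne0$. Then there is a sequence of $T'+1$ characters with weights in $[1,d]$, each appearing in the image of the previous one. Following a nonzero row along this sequence gives a light trail. So on $\cG$ we have $v_{T'}=0$, and
\[
Wv=\sum_{t=0}^{T'}A_T\cdots A_{t+1}y_t .
\]
Each $y_t$ has norm at most $1$ and mean zero, so it involves only weights above $d$. For $t\ge1$ its weights are at most $d+2$, so Claim~\ref{cl:uncertainty} gives $\|\one_\cB y_t\|\le2^{-n/3}$. The same claim applied to $v_0$ gives $\|\one_\cB y_0\|\le2\cdot2^{-n/3}$. Condition on the record of the first $t$ gates, which determines $y_t$, and apply Claim~\ref{cl:heavy} to the next $\lfloor d/4\rfloor$ gates. Each term of the sum then has expected norm $e^{-\Omega(n)}$, and there are at most $n^3$ terms.
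\end{proof}

Three claims are left to prove.

\begin{claim}\label{cl:trail}
If $T/(n\log n)$ is a large enough constant or more, then a light trail runs through $T$ given gates with probability $e^{-\Omega(T/n)}$.
\end{claim}

\begin{proof}
Let $z=2^{-9}$. For a mask $\xi$ with weight in $[1,d]$, let $\bm F$ be the sum of $z^{|\xi'|-|\xi|}$ over its successors $\xi'$ under a random gate. If $\xi_i=0$ then $\bm F=1$. Now condition on $\xi_i=1$, which has probability $|\xi|/n$. With probability at most $2\eta$ some control lies in the support of $\xi$, and then $\bm F\le4z^{-2}$. Otherwise $\bm F=z$ for a marked gate and $\bm F\le1+3z$ for an unmarked one. The conditional mean is at most $\frac{31}{32}+3z+8\eta z^{-2}\le\frac{63}{64}$. Hence
\begin{equation}\label{eq:drift}
\E\bm F\le e^{-|\xi|/(64n)}.
\end{equation}

Fix a time $a$ and a mask $\xi$ of weight $m\in[1,d]$. For a light trail $\xi^a=\xi,\xi^{a+1},\dots,\xi^b$, put $\Sigma_b=\frac1n\sum_{t=a}^{b-1}|\xi^t|$. Let $\bm Z_b$ be the sum of $z^{|\xi^b|}e^{\Sigma_b/64}$ over all such trails. By~\eqref{eq:drift}, $(\bm Z_b)_{b\ge a}$ is a nonnegative supermartingale, and $\bm Z_a\le1$.

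Let $\ell=\lfloor T/4\rfloor$. Suppose some light trail starts from $\xi$ at time $a$, lasts $2\ell$ steps, and never has weight below $m$. Along it, $\Sigma_b\ge m\ell/n\ge1$ for $b\ge a+\ell$. There must be a time $b\in[a+\ell,a+2\ell]$ with $|\xi^b|\le\Sigma_b/1000$. Otherwise $\Sigma_b$ would grow by a factor $1+\frac1{1000n}$ at each of $\ell$ steps, and the final weight would exceed $(1+\frac1{1000n})^\ell/1000>n$. At such a time $b$, since $z\ge e^{-7}$,
\[
\bm Z_b\ge e^{\Sigma_b/64-7\Sigma_b/1000}\ge e^{m\ell/(128n)}.
\]
By the maximal inequality, this has probability at most $e^{-m\ell/(128n)}$. The same bound holds for trails running backwards in time, since the successor relation is symmetric.

A light trail through all $T$ gates extends at least $2\ell$ steps in one direction from a time of minimum weight. So the probability that one exists is at most $2(T+1)\sum_{m\ge1}n^me^{-m\ell/(128n)}=e^{-\Omega(T/n)}$.
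\end{proof}

\begin{claim}\label{cl:uncertainty}
If $v$ involves only weights at most $d+2$, then $\|\one_\cB v\|\le2^{-n/3}\|v\|$. In particular, $\|\one_\cB\|\le2^{-n/3}$.
\end{claim}

\begin{proof}
Write $v=\sum_Sv_S$, grouping characters by their set $S$ of nonzero columns. The terms are orthogonal, there are at most $\binom n{\le d+2}\le2^{n/100}$ of them, and $v_S$ depends only on $x_S$. The binary entropy of $1/20$ is less than $0.29$. So for any value of $x_S$, the conditional probability of $\cB$ under $u$ is at most $k^22^{0.29n}2^{-(n-d-2)}\le2^{-0.7n}$. Therefore
\[
\|\one_\cB v\|\le2^{-0.35n}\sum_S\|v_S\|\le2^{-0.35n}\,2^{n/200}\|v\|.\qedhere
\]
\end{proof}

\begin{claim}\label{cl:heavy}
Let $y$ involve only weights above $d$, with $\|y\|\le1$ and $\|\one_\cB y\|\le\zeta:=2\cdot2^{-n/3}$. Then for $\ell=\lfloor d/4\rfloor$ we have $\E\|A_\ell\cdots A_1y\|^2\le e^{-\Omega(n)}$.
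\end{claim}

\begin{proof}
Fix $t\le\ell$ and any record, and let $v=A_t\cdots A_1y$. Write $v=v'+v''$, where $v'$ and $v''$ are the images of $\one_{\cB^c}y$ and $\one_\cB y$. Then $\|v''\|\le\zeta$. A gate changes distances by at most one, so $v'$ is supported on matrices whose rows are at pairwise distance more than $n/20-\ell\ge\ell$.

Let $|S|=\ell$. All weights in $v$ exceed $d-2\ell\ge\ell$, so $E_Sv=0$, and hence $\|E_Sv'\|\le\zeta$. Among the matrices with a given $x_S$, those whose rows are distinct outside $S$ form a single orbit of $G_{S^c}$. This orbit contains at least half of these matrices, and $v'$ vanishes on the others. It follows that $\|P_{S^c}v'\|\le\sqrt2\,\|E_Sv'\|$, and so $\|P_{S^c}v\|\le3\zeta$. Summing over $S$,
\[
\sum_{|S|=\ell}\|P_{S^c}v\|^2\le9\zeta^2\,2^{n/100}\le2^{-n/2}.
\]
By Theorem~\ref{thm:structure}(ii), either $\|v\|^2\le2^{-n/2}$ or $\cE(v)\ge\delta\|v\|^2$, where $\delta=\ell/(C_0n)=\Omega(1)$. In both cases~\eqref{eq:half} gives $\E\|A_{t+1}v\|^2\le(1-\delta/2)\|v\|^2+2^{-n/2}$. Iterating, we get the bound $e^{-\delta\ell/2}+\ell2^{-n/2}$.
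\end{proof}

\section{Mixing of the Circuit Chain via Flat and Generic States}\label{sec:main}

We now prove Theorem~\ref{thm:main}. Fix $\beta$ and let $k\le2^{(1-\beta)n}$. Choose $0<\sigma\le\min\{\eta,\beta/16\}$ so small that $\binom n{\le\sigma n}\le e^{c_1n/8}$, and let $s=\lfloor\sigma n\rfloor$. Put $C_2=80C_0/\beta$.

We run the chain in stages of $T=nL$ gates, where $L$ is an integer with
\begin{equation}\label{eq:range}
C_3(k+\log n)\le L\le2C_0nk .
\end{equation}
Here $C_3\ge\max\{C_1,C_2\}$ is a large constant, and $n$ is large in terms of $\beta$ and $C_3$. Implied constants in this section depend only on $\beta$. In particular, taking $C_3$ large ensures that $T^2e^{-\Omega(L)}=e^{-\Omega(L)}$.

Let $r=\max\{1,\lfloor L/(5C_0n)\rfloor\}$. We distinguish two cases.
\begin{itemize}
\item The \emph{short case} is $L\le C_2n$. Then $k\le n$ and $4T\le n^3$, so Section~\ref{sec:trails} applies.
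\item The \emph{long case} is $L>C_2n$. Then $r\ge L/(10C_0n)\ge\max\{8/\beta,k/n\}$ and $2r\le k$.
\end{itemize}

\begin{definition}[Generic states and scrambling permutations]
A state $x$ is \emph{generic} if, for every $S$ of size $s$, the matrix $x_{S^c}$ has more than $k-r$ distinct rows. A permutation $g$ of $\bits^n$ is \emph{scrambling} if, for all $S,S'$ of size $s$ and all $p,p'\in\bits^s$, the count
\[
Z=\#\{y\in\bits^n:\ y_S=p,\ g(y)_{S'}=p'\}
\]
is at most $2\mu$, where $\mu=2^{n-2s}$.
\end{definition}

\begin{lemma}\label{lem:typical}
Let $\bm g$ be a random circuit with between $T$ and $4T$ gates, and let $x\in\Theta_{k,N}$. With probability $1-e^{-\Omega(L)}$, the state $\bm gx$ is generic and $\bm g$ is scrambling.
\end{lemma}

\begin{proof}
\emph{The short case.} Here $n=\Omega(L)$. States outside $\cB$ are generic, so the first assertion follows from Lemma~\ref{lem:distance}. For the second, let $\widehat g(\xi,\xi')=\E_{\bm y}[\chi_\xi(\bm y)\chi_{\xi'}(g(\bm y))]$. Expanding the two indicators that define $Z$ in characters gives
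\[
Z/\mu\le1+\sum_{1\le|\xi|,|\xi'|\le s}|\widehat g(\xi,\xi')| .
\]
Apply Lemma~\ref{lem:window} with two rows and $v=\chi_\xi\otimes\chi_\xi$. Its hypothesis holds by Claim~\ref{cl:uncertainty}. The inner product $\langle\chi_{\xi'}\otimes\chi_{\xi'},Wv\rangle$ is the mean of $\widehat{\bm g}(\xi,\xi')^2$ given the record, so $\E[\one_\cG\,\widehat{\bm g}(\xi,\xi')^2]\le e^{-c_1n}$. The sum above, multiplied by $\one_\cG$, therefore has mean at most $\binom n{\le s}^2e^{-c_1n/2}\le e^{-c_1n/4}$. So $\bm g$ fails to be scrambling with probability at most $e^{-c_1L}+e^{-c_1n/4}$.

\emph{The long case.} We have $e^{-L/C_0}\le N^{-5r}$. By~\eqref{eq:pointwise}, the law of $\bm g$ on any $2r$ or fewer inputs is pointwise within a factor $1\pm N^{-3r}$ of uniform.

If $\bm gx$ is not generic, then there are a set $S$ and a forest with $r$ edges on the rows such that adjacent rows agree outside $S$. There are at most $2^n\binom{k^2}r\le2^n(ekn)^r$ choices. For independent uniform rows, a given choice occurs with probability $2^{-(n-s)r}$. The forest touches at most $2r$ rows, so by~\eqref{eq:falling}, conditioning them to be distinct costs a factor of at most $e^{2r}$. The total probability is at most
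\[
2^{n+1}\big(e^3kn2^{-(n-s)}\big)^r\le2^{n+1}2^{-\beta nr/2}\le2^{-\beta nr/4}.
\]

For a uniformly random permutation, $Z$ is hypergeometric with mean $\mu$ and at most $N$ draws. Hoeffding's inequality for sampling without replacement~\cite{Hoe63} gives $\Pr[|Z-\mu|\ge y]\le2e^{-2y^2/N}$, and hence $\E(Z-\mu)^{2r}\le(rN)^r$. Now $(Z-\mu)^{2r}$ is a sum of at most $N^{2r}$ terms, each bounded by $1$ and depending on at most $2r$ values of the permutation. Passing to $\bm g$ thus changes its mean by at most $1$. Since $r\le k$ and $4s\le\beta n/4$,
\[
\Pr[Z>2\mu]\le2\big(rN/\mu^2\big)^r=2\big(r2^{4s}/N\big)^r\le2\cdot2^{-3\beta nr/4}.
\]
A union bound over the at most $2^{3n}$ choices of $S,S',p,p'$ leaves at most $2^{-\beta nr/4}$. Finally, $nr=\Omega(L)$.
\end{proof}

Fix a starting state, and recall the conditional densities $f_t$ from Definition~\ref{def:public}.

\begin{definition}[Flat states]
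A state $x$ is \emph{flat at time $t$} if $f_t(x)\le2^n(P_{S^c}f_t)(x)$ for some $S$ of size $s$.
\end{definition}

\begin{lemma}\label{lem:flat}
For every $a\ge0$, with probability at least $1-e^{-L}$ there is a time $t\in[a,a+T)$ at which $\bm X_t$ is flat.
\end{lemma}

\begin{proof}
Let $Y_t$ be the set of states that are not flat at time $t$. It is determined by $\bm w_1,\dots,\bm w_t$. By Markov's inequality, for every $S$ of size $s$, the set $Y_t$ occupies at most a $2^{-n}$ fraction of each orbit of $G_{S^c}$. By Cauchy--Schwarz, any $v$ supported on $Y_t$ then satisfies $\|P_{S^c}v\|^2\le2^{-n}\|v\|^2$. Since $\binom ns<2^n$, Theorem~\ref{thm:structure}(ii) gives $\cE(v)\ge\frac s{C_0n}\|v\|^2$.

Let $\phi_a=f_a$ and $\phi_{t+1}=P_{\bm w_{t+1}}(\one_{Y_t}\phi_t)$. By~\eqref{eq:dirichlet}, $\E\|\phi_{t+1}\|^2\le(1-\frac s{C_0n})\E\|\phi_t\|^2$. The probability of finding no flat time is
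\[
\E\|\phi_{a+T}\|_1\le N^{k/2}e^{-sL/(2C_0)}\le e^{-L},
\]
because $s\ge\sigma n/2$ and $L\ge C_3k$.
\end{proof}

Two flat times, separated by a scrambling circuit, give a bound on the whole density.

\begin{lemma}\label{lem:density}
There is a function $q$, determined by the first $4T$ wirings, such that
\[
0\le q\le f_{4T},\qquad\|q\|_\infty\le e^{O(L+n)},\qquad\E\|q\|_1\ge1-e^{-\Omega(L)}.
\]
\end{lemma}

\begin{proof}
Let $x$ be generic, let $|S|=s$, and let $\kappa>k-r$ be the number of distinct rows of $x_{S^c}$. Since $\kappa\le2^{n-s}-2$, the orbit of $x$ under $G_{S^c}$ has at least $(2^{n-s}/e)^\kappa$ elements, by~\eqref{eq:falling}. It lies among the $2^{(n-s)k}$ matrices that agree with $x$ on $S$. Hence $(P_{S^c}f_t)(x)\le e^kN^r(E_Sf_t)(x)$. So if $x$ is generic and flat at time $t$, then for some $S$ of size $s$,
\begin{equation}\label{eq:junta}
f_t(x)\le K\,(E_Sf_t)(x),\qquad\text{where }K=2^ne^kN^r .
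\end{equation}

Put $K'=4^n2^ke^LK$ and $J_{t,S}=\{x:(E_Sf_t)(x)>K'\}$. Membership in $J_{t,S}$ depends only on $x_S$, and $u(J_{t,S})\le1/K'$ by Markov's inequality.

Fix times $t_1\in[T,2T)$ and $t_2\in[3T,4T)$, and sets $S_1,S_2$ of size $s$. Condition on all the wirings and on the truth tables of gates $t_1+1,\dots,t_2$. Let $g$ be the permutation these gates compute, and suppose it is scrambling. Under this conditioning $\bm X_{t_1}$ still has density $f_{t_1}$, and $J=J_{t_2,S_2}$ is fixed.

Let $\bm Y$ have density $E_{S_1}f_{t_1}$. Given $\bm Y_{S_1}$, its rows are independent and uniform on subcubes. As $g$ is scrambling, each row of $(g\bm Y)_{S_2}$ takes any given value with conditional probability at most $2\cdot2^{-s}$. Hence $\Pr[g\bm Y\in J]\le2^ku(J)$, and
\begin{equation}\label{eq:bad}
\Pr\big[\bm X_{t_1}\text{ satisfies~\eqref{eq:junta} with }(t_1,S_1),\text{ and }\bm X_{t_2}\in J\big]\le K\Pr[g\bm Y\in J]\le4^{-n}e^{-L}.
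\end{equation}

By Lemmas~\ref{lem:typical} and~\ref{lem:flat} and a union bound, the following all hold with probability $1-e^{-\Omega(L)}$.
\begin{itemize}
\item The state $\bm X_t$ is generic for every $t\in[T,4T)$.
\item Each of $[T,2T)$ and $[3T,4T)$ contains a flat time.
\item For all $t_1,t_2$ as above, the circuit between them is scrambling.
\item The event in~\eqref{eq:bad} fails for all $t_1,t_2,S_1,S_2$.
\end{itemize}
When they do, take flat times $t_1$ and $t_2$ in the two intervals, and sets $S_1$ and $S_2$ for which~\eqref{eq:junta} holds. The last item gives $\bm X_{t_2}\notin J_{t_2,S_2}$, and so $f_{t_2}(\bm X_{t_2})\le KK'$.

Let $q$ be the density, given the wirings, of $\bm X_{4T}$ restricted to the event that $f_t(\bm X_t)\le KK'$ for some $t\in[3T,4T)$. We have just shown that $\E\|q\|_1\ge1-e^{-\Omega(L)}$. Averaging does not increase the supremum norm, so
\[
q\le\sum_{t=3T}^{4T-1}P_{\bm w_{4T}}\cdots P_{\bm w_{t+1}}\big(f_t\one_{\{f_t\le KK'\}}\big)\le TKK'=e^{O(L+n)}.\qedhere
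\]
\end{proof}

A bounded number of further stages removes the remaining deficit.

\begin{lemma}\label{lem:finish}
There is an integer $R=O(1)$ such that $\Delta((4+R)T)\le e^{-\Omega(L)}$.
\end{lemma}

\begin{proof}
\emph{The long case.} Here $\|q\|\le e^{O(L)}$. Since $q$ is supported on $\Theta_{k,N}$, the function $P_{[n]}q$ is $\|q\|_1$ times the density of $\pi$. Applying~\eqref{eq:l2} to $q$ and the next $RT$ gates,
\[
\Delta((4+R)T)\le\E[1-\|q\|_1]+e^{O(L)}e^{-RL/(2C_0)}.
\]
This is $e^{-\Omega(L)}$ for a large enough constant $R$.

\emph{The short case.} Here $\|q\|\le e^{C_4n}$ for some $C_4=O(1)$. Let $R=\lceil C_4/c_1\rceil+1$. For $j=1,\dots,R$, let $W_j$ and $\cG_j$ be the operator and the event that Lemma~\ref{lem:window} assigns to stage $4+j$. Define
\[
q_0=q,\qquad q_j=W_j(\one_{\cB^c}q_{j-1}),\qquad m_j=\|q_j\|_1\le1 .
\]
The function $v=\one_{\cB^c}q_{j-1}-m_j$ has mean zero, and $\|v\|\le\|q_{j-1}\|$. By Claim~\ref{cl:uncertainty}, $\|\one_\cB v\|=m_j\|\one_\cB\|\le2^{-n/3}\|q_{j-1}\|$. Since $W_jv=q_j-m_j$, Lemma~\ref{lem:window} gives
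\[
\E\big[\one_{\cG_j}\|q_j-m_j\|\ \big|\ \text{earlier records}\big]\le e^{-c_1n}\|q_{j-1}\| .
\]
So the numbers $a_j=\E[\one_{\cG_1\cap\dots\cap\cG_j}\|q_j\|]$ satisfy $a_j\le1+e^{-c_1n}a_{j-1}$, and therefore $a_{R-1}\le3$. One more application gives
\[
\E\big[\one_{\cG_1\cap\dots\cap\cG_R}\|q_R-m_R\|\big]\le3e^{-c_1n}.
\]
By Lemmas~\ref{lem:density} and~\ref{lem:distance}, the discarded mass satisfies
\[
\E[1-m_R]\le\E[1-\|q\|_1]+\sum_{j=0}^{R-1}\Pr[\bm X_{(4+j)T}\in\cB]\le e^{-\Omega(L)}.
\]

Let $F=W_R\cdots W_1f_{4T}$. This is the density of $\bm X_{(4+R)T}$ given all the wirings and the records of the last $R$ stages. We have $F\ge q_R$, so $\|F-1\|_1\le2(1-m_R)+\|q_R-m_R\|$. Also $\|F-1\|_1\le2$ always, and each $\cG_j$ fails with probability at most $e^{-c_1L}$. Hence $\E\|F-1\|_1\le e^{-\Omega(L)}$. By convexity, forgetting the exposed truth tables can only decrease this quantity. Finally, $\|u-\pi\|_{\mathrm{TV}}\le k^2/N=e^{-\Omega(L)}$.
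\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $n$ is bounded in terms of $\beta$, the theorem follows from~\eqref{eq:pointwise}. Otherwise let $L=\lceil C(k+\log(n/\eps))\rceil$ for a large constant $C\ge C_3$. If $L>2C_0nk$, then~\eqref{eq:pointwise} gives $\Delta(nL)\le e^{-L/(4C_0)}\le\eps$. If not, then~\eqref{eq:range} holds, and Lemma~\ref{lem:finish} gives $\Delta((4+R)nL)\le e^{-\Omega(L)}\le\eps$. In both cases the number of gates is $O_\beta(nk+n\log(n/\eps))$.
\end{proof}

\end{document}
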